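# Global evolution of strained elastic films by surface diffusion: islands and cracks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the surface diffusion equation for two-dimensional epitaxially strained films, without curvature regularization and for arbitrary initial profiles of finite length. The flow takes place among graphs that may touch the substrate and may contain vertical walls and cuts. At almost every time the profile is $C^1$ away from finitely many tips, where Griffith's criterion holds. We then follow the Asaro–Tiller–Grinfeld instability into the nonlinear regime. Thin films break into islands in finite time, starting from arbitrarily small perturbations of the flat film. Thick films are split by exponentially thin fissures. For a class of smooth symmetric data, the fissure closes in finite time to a crack with unbounded stress.

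## 1. Introduction

This paper concerns the fate of an epitaxially strained film whose flat shape is unstable. The film is two-dimensional and $b$-periodic, and it rests on an elastic half-plane with the same isotropic moduli. Because of the lattice mismatch, a flat film stores an elastic energy $\sigma^2$ per unit area. Atoms diffuse along the free surface, whose outer normal velocity is
$$V=\mu_{ss},\qquad \mu=\gamma\kappa+W. \tag{1.1}$$
Here $s$ is arclength, $\kappa$ is the curvature, $\gamma$ is the surface tension, and $W$ is the trace of the elastic energy density at equilibrium. Equation (1.1) is an $H^{-1}$-gradient flow [4] of
$$E=\gamma L-U,$$
where $L$ is the length of one period and $U\ge0$ is the elastic energy released with respect to the flat film of the same mean thickness $d$.

The flat film is linearly unstable when $b>b_c:=\pi\gamma/(2\sigma^2)$, as found by Asaro and Tiller [2] and Grinfeld [15]. The outcome of the instability is known from computations and special solutions. Thin films break into islands [19, 1]. In thick solids the grooves sharpen into cusps with the stress field of a crack [24, 7, 20].

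The static theory allows for both phenomena. Bonnetier and Chambolle [3] relaxed the energy to graphs with vertical cuts. Fonseca, Fusco, Leoni and Morini [10] proved that local minimizers have finitely many cusps and cuts and otherwise meet the substrate at zero angle.

For the evolution, the same authors obtained short-time existence after adding a curvature regularization, in two dimensions [11] and in three [12]. The latter paper, which is our starting point, also treats data near a stable flat film for all times. Fusco, Julin and Morini [13, 14] removed the regularization, again for short times or near strictly stable equilibria. Kubin [16] studied a variational scheme for the planar flow. Dal Maso, Fonseca and Leoni [9] proved short-time existence for regularized islands with moving contact lines. Singularities without elasticity are the subject of [23]. To our knowledge, no published result continues (1.1) globally for large data, or beyond the appearance of an island or a crack.

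We prove the following.

* **Global existence** (Theorem 3.4). Every profile of finite length is the initial datum of a global weak solution. At almost every time there are finitely many tips. The energy release rate is exactly $2\gamma$ at each tip above the substrate, and at least $2\gamma$ at a tip on the substrate. Griffith's criterion is thus obtained from an approximation scheme that contains no law of fracture.
* **Islands** (Theorem 4.1). Suppose that $b>b_c$, that $b/b_c\notin\mathbb N$, and that $d$ is small. Then every weak solution with less energy than the flat film uncovers a set of positive length on the substrate, at all times outside a set of finite measure.
* **Cracks** (Theorems 4.3 and 4.4). If $d$ is large, every weak solution with $E<0$ is split down to the substrate by fissures of width at most $e^{-d/C}$. For every period $b>2\gamma/\sigma^2$ there are smooth even data for which every even weak solution develops, in finite time, a crack of zero width with unbounded stress.

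We use the minimizing movements scheme of [12], without the curvature term, and then let its bound on the slope tend to infinity. The key observation is that the multiplier of the slope constraint and the tangent angle $\vartheta$ combine into a single function $\Theta$. It satisfies $\gamma\Theta_s=W-\mu$, and $\vartheta$ is its truncation. Since $W\ge0$, the function $\Theta$ is bounded in $BV$ regardless of the slope. Griffith's criterion records the mass of $W$ that concentrates where $\vartheta$ jumps by $\pi$. To produce cracks, we show that a long wall can be held open only by a large integral of $W$ near its foot. We then prove that a symmetric fissure of positive width cannot supply it.

The scope of these results should be made clear. As in [3, 10, 11, 12], overhangs are excluded from the model, and this constraint is active on the walls of the fissures. We do not show that the first singularity of a classical solution that is free to overhang is a cusp. We do not prove uniqueness. Finally, the region occupied by the film is determined at each time, but the depths of closed cracks are described by a probability measure, because a closed crack can advance without moving any mass.

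Section 2 sets up the problem and the discrete scheme. Section 3 proves existence, and Section 4 treats thin and thick films. The auxiliary results on elasticity are collected in the Appendix.

## 2. Setting of the problem

Let $\mathbb T:=\mathbb R/b\mathbb Z$. Functions are periodic in $x$, and integrals extend over one period. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $b,\gamma,\sigma$.

A *profile* $\Gamma$ is a curve $z(s)=(x(s),y(s))$, $s\in\mathbb R$, with
$$z(s+L)=z(s)+be_1,\qquad z'=(\cos\vartheta,\sin\vartheta),\qquad|\vartheta|\le\pi/2,\qquad y\ge0 .$$
We write $\nu:=(-\sin\vartheta,\cos\vartheta)$, $dx=\cos\vartheta\,ds$ and $dy=\sin\vartheta\,ds$. Set
$$h(x):=\min\{y:(x,y)\in\Gamma\},\qquad \Omega:=\{y<h(x)\},\qquad F:=\{y\ge h(x)\}.$$
The open set $\Omega$ consists of the film and the substrate $\{y<0\}$. The mean thickness $d$ is defined by $bd=\int h\,dx$. A vertical cut is traversed twice and belongs to $F$. The profile is *even* if $z(-s)=(-x(s),y(s))$ for a suitable origin of $s$.

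We describe the stress by its Airy function. Let $S:=\sigma e_2\otimes e_2$. Let $\mathcal X(F)$ be the set of $\chi\in H^2_{\rm loc}(\mathbb T\times\mathbb R)$ such that $D^2\chi-S\in L^2(\Omega)$ and such that $\chi$ and $\nabla\chi$ have zero trace on every vertical half-line contained in $F$. Define
$$U(\Gamma):=\min_{\chi\in\mathcal X(F)}\int_\Omega|D^2\chi-S|^2,\qquad E(\Gamma):=\gamma L-U(\Gamma).\tag{2.1}$$
From now on $\chi$ is the unique minimizer, which is biharmonic in $\Omega$. This is the classical complementary energy principle. The stress in the film is a constant multiple of $\operatorname{cof}D^2\chi$, and the stored elastic energy is
$$\mathcal E:=\sigma^2\int h\,dx-U .$$
By Lemma 5.1, $0\le U\le\sigma^2bd$. The flat film has $E=\gamma b$.

For a smooth compactly supported vector field $X$ set
$$R(X):=\int_\Omega T(\chi,X),\qquad T(\chi,X):=4\chi_{ij}\chi_{kj}\partial_iX_k+2\chi_{ij}\chi_k\partial_{ij}X_k-|D^2\chi|^2\operatorname{div}X .$$
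This is the first variation of $\mathcal E$; see Lemma 5.2. Inside $\Omega$ we have
$$T(\chi,X)=2D^2\chi:D^2(X\cdot\nabla\chi)-\operatorname{div}(|D^2\chi|^2X).\tag{2.2}$$
Hence $R(X)$ depends only on the values of $X$ near $\Gamma$. For a field without compact support, we define $R(X)$ by cutting $X$ off away from $\Gamma$.

We denote by $W$ the nontangential trace of $|D^2\chi|^2$, taken from the side opposite to $\nu$. By Lemmas 5.3 and 5.4 it exists almost everywhere if $\Gamma$ is a Lipschitz graph, or if $d\vartheta\ge-K\,ds$ for some $K$. In the first case $R(X)=\int WX\cdot\nu\,ds$. In the second case we call *tips* the finitely many points $z_j=z(s_j)$ at which $\vartheta$ jumps from $-\pi/2$ to $\pi/2$.

### 2.1. Local equilibrium

Let $[\theta]_\alpha$ be the truncation of $\theta$ to $[-\alpha,\alpha]$, and let $B_\alpha(\Theta):=\int_0^\Theta\sin[\theta]_\alpha\,d\theta$. The next definition extends the second equation in (1.1) to all profiles.

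**Definition 2.1.** A *state* is a pair $(\Gamma,\mu)$, with $\mu\in H^1(\mathbb R/L\mathbb Z)$, for which there is an $L$-periodic function $\Theta$ of bounded variation such that $\vartheta=[\Theta]_{\pi/2}$ and:

(a) $\gamma\,d\Theta\ge-\mu^+ds$.

(b) $W\in L^1(ds)$, and $\Theta$ is absolutely continuous between tips. Moreover $\gamma\Theta_s=W-\mu$ a.e. on $\{y>0\}$, and $\mu\le W$ a.e. on $\{y=0\}$.

(c) For all $X$,
$$R(X)=\int WX\cdot\nu\,ds+\sum_j(H_j,G_j)\cdot X(z_j),$$
where $H_j=-\gamma(\Theta(s_j+)+\Theta(s_j-))$, $G_j=2\gamma$ if $y(s_j)>0$, and $G_j\ge2\gamma$ if $y(s_j)=0$.

The *dissipation* of the state is $\mathcal D:=\int\mu_s^2\,ds$.

Since $\kappa=-\vartheta_s$, condition (b) gives $\mu=\gamma\kappa+W$ off the substrate and off vertical segments. The difference $\Theta-\vartheta$ is the reaction that prevents overhangs. The number $G_j$ is Rice's $J$-integral [17], that is, the energy release rate at the tip. Thus (c) contains Griffith's criterion.

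**Proposition 2.2.** *Let $(\Gamma,\mu)$ be a state, and set $\omega:=W\,dx+\sum_jG_j\delta_{s_j}$.*

*(i) $\Gamma$ is a $C^1$ curve away from its tips. In particular, it meets the substrate tangentially except at tips.*

*(ii) We have*
$$-\mu^+dx\le\gamma\,d(\sin\vartheta)\le\omega-\mu\,dx,\tag{2.3}$$
*and the second inequality is an equality on $\{y>0\}$. For smooth $\eta(x,y)$ and $\xi(x)$,*
$$R(\eta e_2)=\int\eta\,d\omega,\qquad\int d\omega=\sigma^2b,\qquad\max\mu\le\sigma^2+\operatorname{osc}\mu,\tag{2.4}$$
$$R(\xi e_1)=\gamma\int(1-\cos\vartheta)\,\xi'\,dx-\int\mu\,\xi\,dy.\tag{2.5}$$

*(iii) If $Q_\rho$ is the square of half-side $\rho<b/2$ centered at a tip, then $\int_{Q_\rho}|D^2\chi|^2\ge c\rho$. In particular, the stress is unbounded there.*

*(iv) There is a tip on the line $x=x_0$ if and only if $h$ has a cusp at $x_0$, meaning that $h'(x)\to\pm\infty$ as $x\to x_0^\pm$. The profile is determined by the $L^1$ class of $h$ and the heights of the tips.*

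*Proof.* Part (i) follows from (b). Almost everywhere on $\{y=0\}$ we have $\vartheta=\Theta=\Theta_s=0$. So (2.3) follows from (b) and (c), since $\sin\vartheta$ jumps by $2$ at a tip.

The first identity in (2.4) is contained in (c), and the second follows from Lemma 5.2. Integrating (2.3) gives $\int\mu\,dx\le\sigma^2b$, whence the bound on $\mu$.

For $|\Theta|\ge\pi/2$ we have $B_{\pi/2}(\Theta)=1+|\Theta|-\pi/2$. Therefore (b) and (c) give
$$R(\xi e_1)=-\int\xi\,\bigl(\gamma\,dB_{\pi/2}(\Theta)+\mu\,dy\bigr).$$
We integrate by parts and note that $B_{\pi/2}(\Theta)=1-\cos\vartheta$ wherever $\cos\vartheta\ne0$. This proves (2.5).

For (iii), take a cutoff $\eta$ adapted to $Q_\rho$. By Lemma 5.1(i), $2\gamma\le R(\eta e_2)\le C\rho^{-1}\int_{Q_\rho}|D^2\chi|^2$.

Finally, $\sin\vartheta+Kx$ is nondecreasing in $s$ for $K=\max\mu^+/\gamma$. So a tip forces a cusp. While the curve stays on one vertical line, $\sin\vartheta$ is nondecreasing with values $\pm1$. Hence the curve either moves monotonically on that line or turns once, at a tip. At a cusp, $\sin\vartheta$ must pass from $-1$ to $1$ on the line, which gives a tip. ∎

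### 2.2. The incremental minimum problem

Fix $\Lambda=\tan\alpha>0$, and let $\mathcal K_\Lambda$ be the set of periodic functions $k\ge0$ with $|k'|\le\Lambda$.

**Definition 2.3.** A pair $(h,\mu)\in\mathcal K_\Lambda\times H^1(\mathbb T)$ is a *$\Lambda$-state* if $h$ minimizes on $\mathcal K_\Lambda$ the convex functional
$$k\mapsto\int\Bigl(\gamma\sqrt{1+k'^2}+(W-\mu)k\Bigr)dx,\tag{2.6}$$
where $W$ is the trace associated with $h$.

**Lemma 2.4.** *For a $\Lambda$-state with $h\not\equiv0$ there is a periodic absolutely continuous $\Theta$ such that*
$$\vartheta=[\Theta]_\alpha,\qquad\gamma\Theta_s=(W-\mu)1_{\{h>0\}},\qquad-\mu^+\le\gamma\Theta_s\le W-\mu.\tag{2.7}$$
*Moreover, $\|\mu\|_\infty\le\sigma^2+\operatorname{osc}\mu$.*

*Proof.* The function $k\equiv1$ satisfies the constraint $k\ge0$ strictly in $C(\mathbb T)$. This constraint therefore has a Lagrange multiplier, which is a measure $\varrho\ge0$ supported in $Z:=\{h=0\}$. Adding constants to $k$ shows that $(W-\mu)dx-\varrho=Dq$ for a periodic $q\in BV$.

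It follows that $h'$ minimizes $\int(\gamma\sqrt{1+p^2}-qp)\,dx$ among functions with $|p|\le\Lambda$ and $\int p\,dx=0$. We absorb the multiplier of the last constraint into $q$. Pointwise minimization then shows that $\gamma\sin\vartheta$ is the truncation of $q$ to $[-\gamma\sin\alpha,\gamma\sin\alpha]$.

Each $x_0\in Z$ is a minimum point of $h$, so $q(x_0-)\le0\le q(x_0+)$. Since $q$ can jump only downward, and only on $Z$, it is continuous and vanishes on $Z$. By the coarea formula $|Dq|(Z)=0$. Hence
$$Dq=(W-\mu)1_{\{h>0\}}dx,\qquad(W-\mu)1_Z\,dx=\varrho\ge0 .$$
Let $\Theta:=\arcsin(q/\gamma)$ for $|q|\le\gamma\sin\alpha$, continued affinely as a $C^1$ function of $q$. Then $dq=\gamma\cos\vartheta\,d\Theta$, and (2.7) follows.

Finally, $\int\mu\,dx\le\int W\,dx=\sigma^2b$ and $\int\mu h\,dx=\int(Wh+qh')\,dx\ge0$. So $\min\mu\le\sigma^2$ and $\max\mu\ge0$. ∎

Let $h_0\in\mathcal K_\Lambda$ have mean thickness $d>0$, and fix a time step $\tau$. Given $h_{i-1}$, put $J_{i-1}:=\sqrt{1+(h_{i-1}')^2}$. For $h\in\mathcal K_\Lambda$, let $v_h$ be the periodic solution with zero mean of
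$$(v_h'/J_{i-1})'=h-h_{i-1}-\frac1b\int(h-h_{i-1})\,dx .$$
We define $h_i$ as a minimizer on $\mathcal K_\Lambda$ of
$$\gamma L(h)+\mathcal E(h)+\frac1{2\tau}\Bigl(\int h\,dx-bd\Bigr)^2+\frac1{2\tau}\int\frac{(v_h')^2}{J_{i-1}}\,dx.\tag{2.8}$$

**Proposition 2.5.** *A minimizer $h_i$ exists. With $\mu_i:=\tau^{-1}\bigl(v_{h_i}-\int h_i\,dx+bd\bigr)$, the pair $(h_i,\mu_i)$ is a $\Lambda$-state. If $h_{i-1}$ is even, the same holds when (2.8) is minimized among even functions.*

*Proof.* Existence follows from the Arzelà–Ascoli theorem and Lemma 5.1(ii). Let $k\in\mathcal K_\Lambda$ and $\varphi:=k-h_i$. If $\tilde\varphi\ge\varphi$ is smooth, Lemma 5.2 gives, for $t>0$,
$$\mathcal E(h_i+t\varphi)\le\mathcal E(h_i+t\tilde\varphi)=\mathcal E(h_i)+t\int W\tilde\varphi\,dx+o(t).$$
So the upper right derivative of $\mathcal E$ in the direction $\varphi$ is at most $\int W\varphi\,dx$. The last two terms of (2.8) have derivative $-\int\mu_i\varphi\,dx$. Since the length is convex, $h_i$ minimizes (2.6).

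In the even case $W$ and $\mu_i$ are even, so replacing $k$ by its even part does not increase (2.6). ∎

## 3. Existence of the evolution

**Definition 3.1.** Let $\Gamma_0$ be a profile with height function $h_0$. A *weak solution* with initial datum $\Gamma_0$ consists of a map $h\in C([0,\infty);L^1(\mathbb T))$ with $h(0)=h_0$, and a measurable family $(p_t)$ of probability measures on the set of states, with the following properties. We write $\langle\cdot\rangle_t$ for the mean with respect to $p_t$.

(i) For a.e. $t$, $p_t$-almost every state has height function $h(t)$ in $L^1$.

(ii) For all $t>0$ and all smooth $\varphi(x,y)$,
$$\int_{\mathbb T}\int_{h_0(x)}^{h(x,t)}\varphi\,dy\,dx=-\int_0^t\Bigl\langle\int\mu_s\,(\varphi\circ z)_s\,ds\Bigr\rangle_{t'}dt'.$$

(iii) For a.e. $t$ and $p_t$-almost every state,
$$E(\Gamma)+\frac12\int_0^t\langle\mathcal D\rangle_{t'}\,dt'\le E(\Gamma_0).$$

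The solution is *even* if almost all of its profiles are even.

Condition (ii) is the weak form of $V=\mu_{ss}$, and it shows that $d$ is conserved. By Proposition 2.2(iv), the profiles at a given time differ at most in the depths of their cracks. In particular, there is only one profile when $h(t)$ has no cusp.

We first let $\tau\to0$.

**Proposition 3.2.** *Let $h_0\in\mathcal K_\Lambda$ with $d>0$. There are a continuous $h$ with $h(0)=h_0$ and a function $\mu\in L^2_{\rm loc}([0,\infty);H^1(\mathbb T))$ such that $(h(t),\mu(t))$ is a $\Lambda$-state for a.e. $t$, and*
$$h_t=(\mu_x/J)_x,\qquad E(h(t))+\frac12\int_0^t\mathcal D\,dt'\le E(h_0),\qquad J:=\sqrt{1+h_x^2}.\tag{3.1}$$
*If $h_0$ is even, then $h$ and $\mu$ can be chosen even.*

*Proof.* Comparing $h_j$ with $h_{j-1}$ in (2.8) and summing, we get
$$(\gamma L+\mathcal E)(h_i)+\frac1{2\tau}\Bigl(\int h_i\,dx-bd\Bigr)^2+\frac\tau2\sum_{j\le i}\int\frac{(\mu_j')^2}{J_{j-1}}\,dx\le(\gamma L+\mathcal E)(h_0).$$
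Let $h^\tau,\mu^\tau$ be the piecewise constant interpolants. By Lemma 2.4, $\mu^\tau$ is bounded in $L^2_{\rm loc}(H^1)$. The $h^\tau$ are equi-Lipschitz in $x$, and $\|h^\tau(t)-h^\tau(t')\|_{H^{-1}}=O\bigl((|t-t'|+\tau)^{1/2}\bigr)$. Along a subsequence, $h^\tau\to h$ locally uniformly and $\mu^\tau\rightharpoonup\mu$, and $h(t)$ has mean thickness $d$.

By (2.7), the total variation of $h^\tau_x(t)$ is at most $C(\Lambda)\|\mu^\tau(t)\|_\infty$. The inequality $\|f'\|_1^2\le C\|f\|_1\,|Df'|(\mathbb T)$ then shows that $h^\tau_x\to h_x$ in $L^1_{\rm loc}(dx\,dt)$. Thus $J^\tau$ and its time translate by $\tau$ converge to $J$ boundedly and in measure. This gives (3.1).

By Lemma 5.1(ii), for each $t$ and each smooth $\varphi(x)$,
$$\int W^\tau\varphi\,dx=R^\tau(\varphi e_2)\to\int W\varphi\,dx .$$
The measures $W^\tau dx$ all have mass $\sigma^2b$, so they converge weakly. We may therefore pass to the limit in the minimality of (2.6), after multiplying by a nonnegative function of $t$ and integrating. Letting $k$ range over a countable $W^{1,1}$-dense subset of $\mathcal K_\Lambda$ concludes the proof. ∎

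Next we remove the bound on the slope.

**Proposition 3.3.** *Let $\Lambda_n\to\infty$, and let $(h_n,\mu_n)$ be $\Lambda_n$-states with mean thickness $d$ and with bounded $L_n$ and $\mathcal D_n$. Parametrize them by arclength, starting from $x=0$. Then a subsequence converges locally uniformly to a state $(\Gamma,\mu)$, and*
$$L_n\to L,\qquad\vartheta_n\to\vartheta\ \text{a.e.},\qquad(\mu_n)_s\rightharpoonup\mu_s\ \text{in }L^2_{\rm loc},\qquad E(h_n)\to E(\Gamma).$$

*Proof.* **Step 1.** By Lemma 2.4 the $\mu_n$ are bounded in $H^1$, and $(\Theta_n)_s\ge-K$ for a fixed $K$. Each $\Theta_n$ is periodic and vanishes at a maximum point of $h_n$. So the $\Theta_n$ are bounded in $BV$, and by Helly's theorem a subsequence converges pointwise to some $\Theta$. This gives the convergence of the curves and of their tangents, and property (a).

Lemma 5.1(ii) gives $\chi_n\to\chi$ in $H^2_{\rm loc}$, and the convergence of the energies. By (2.7), $\int W_n\,ds\le\int|\mu_n|\,ds+\sigma^2b$. We may thus assume that the measures $W_n\,ds$ and $W_n\nu_n\,ds$ converge weakly.

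**Step 2.** Let $s_0$ not be a tip. The functions $\vartheta_n+Ks$ are monotone. Hence, on a small interval $I$ around $s_0$, the angles $\vartheta$ and $\vartheta_n$, for $n$ large, lie in a fixed interval of length less than $\pi$. By Lemma 5.4 there are charts $O_n$ and $O$ over $I$ with the same direction $e$ and the same depth, and $\nu_n\cdot e\ge\lambda>0$ on $I$.

If $\zeta$ is supported close to $z(s_0)$, Lemma 5.3 gives
$$\int_IW_n\,\zeta\,\nu_n\cdot e\,ds=\int_{O_n}T(\chi_n,\zeta e)\longrightarrow\int_OT(\chi,\zeta e)=\int_IW\zeta\,\nu\cdot e\,ds.\tag{3.2}$$
So near $s_0$ the limit of $W_n\,ds$ is at most $\lambda^{-1}W\,ds$. By (2.7), $\Theta$ is absolutely continuous there.

Monotone functions that converge to a continuous limit do so locally uniformly. Thus $\nu_n\to\nu$ uniformly near $s_0$, and (3.2) improves to $W_n\,ds\rightharpoonup W\,ds$. Passing to the limit in (2.7) gives $\gamma\Theta_s\le W-\mu$, with equality on $\{y>0\}$. Since $\Theta_s=0$ a.e. on $\{y=0\}$, this proves (b).

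**Step 3.** By Step 2, the limit of $W_n\nu_n\,ds$ is $W\nu\,ds$ plus atoms $(H_j,G_j)$ at the tips. Since $R_n(X)\to R(X)$, it only remains to identify these atoms. On $I_\delta:=(s_j-\delta,s_j+\delta)$, (2.7) gives
$$\int_{I_\delta}W_n\sin\vartheta_n\,ds=\gamma B_{\alpha_n}(\Theta_n)\Big|_{s_j-\delta}^{s_j+\delta}+O(\delta),$$
$$\int_{I_\delta}W_n\cos\vartheta_n\,ds\ge\gamma\sin\vartheta_n\Big|_{s_j-\delta}^{s_j+\delta}+O(\delta).$$
The second relation is an equality if $h_n>0$ on this arc. Letting $n\to\infty$ and then $\delta\to0$ proves (c). ∎

**Theorem 3.4.** *For every profile $\Gamma_0$ with $d>0$ there is a weak solution on $[0,\infty)$ with initial datum $\Gamma_0$. It can be chosen even if $\Gamma_0$ is even. If (1.1) has a solution by smooth positive graphs on $[0,T)$ starting from $\Gamma_0$, then the weak solution can be chosen to extend it.*

*Proof.* Replace $x(s)$ by $(1-\varepsilon)x(s)+\varepsilon bs/L$, and multiply $y$ by a constant close to $1$. In this way we approximate $\Gamma_0$ by Lipschitz graphs $h_{0,n}$ with the same mean thickness and with converging lengths. They are even if $\Gamma_0$ is, and $E(h_{0,n})\to E(\Gamma_0)$ by Lemma 5.1(ii).

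Choose $\Lambda_n\to\infty$ with $h_{0,n}\in\mathcal K_{\Lambda_n}$, and let $(h_n,\mu_n)$ be given by Proposition 3.2. If a smooth solution is prescribed, we instead follow it up to times $T_n\uparrow T$ and apply Proposition 3.2 from there. This is legitimate, because on $[0,T_n]$ it consists of $\Lambda_n$-states when $\Lambda_n$ is large.

Since $U\le\sigma^2bd$, both $\sup_tL_n(t)$ and $\int_0^\infty\mathcal D_n\,dt$ are bounded. The chain rule applied to (3.1) shows that $(h_n,\mu_n)$ satisfies the identity in Definition 3.1(ii), without the mean. Testing with $\varphi(x)$ and using the $BV$ bound, we find that a subsequence of $h_n$ converges to some $h$ in $C_{\rm loc}([0,\infty);L^1)$.

Regard $t$ as a random variable with law $e^{-t}dt$, and consider
$$Y_n:=\bigl(t,\,L_n(t),\,z_n(t),\,\mu_n(t),\,\mathcal D_n(t)\bigr).$$
Here $z_n$ and $\mu_n$ are viewed as continuous functions of $s/L_n\in[0,1]$. The laws of the $Y_n$ are tight, by the bounds above and Lemma 2.4. By the theorems of Prokhorov and Skorokhod, a subsequence can be realized on one probability space so that it converges almost surely.

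By Proposition 3.3 the limit is almost surely a state, with height function $h(t)$. We define $p_t$ by disintegrating its law with respect to $t$. The quantities $\int(\mu_n)_s(\varphi\circ z_n)_s\,ds$ converge almost surely. They are $O(\mathcal D_n^{1/2})$, hence uniformly integrable, and (ii) follows.

Finally, Fatou's lemma gives $\int_0^t\langle\mathcal D\rangle\le\liminf_n\int_0^t\mathcal D_n$ for every $t$. Together with (3.1) and the almost sure convergence of the energies, this proves (iii). ∎

## 4. Instability of the flat configuration

The results of this section apply to all weak solutions, however they are constructed. We write $E_0:=E(\Gamma_0)$.

### 4.1. The case of a thin film

**Theorem 4.1.** *Let $b>b_c$ and $b/b_c\notin\mathbb N$. There is $d_1>0$ with the following property. Let $h$ be a weak solution with $d\le d_1$ and $E_0<\gamma b$. Then, for all $t$ outside a set of measure at most*
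$$C+C\log\frac{\sigma^2bd}{\gamma b-E_0},$$
*the function $h(t)$ is $C^1$, satisfies $|h_x|\le Cd^{1/3}$, and vanishes on a set of positive length.*

*The condition $E_0<\gamma b$ holds for $h_0=d+a\cos(2\pi x/b)$ for all sufficiently small $a\ne0$.*

*Proof.* **Step 1.** Consider a state with $E\le\gamma b$ and $\mathcal D\le1$. Then
$$\gamma\int(1-\cos\vartheta)\,ds=\gamma(L-b)\le U\le\sigma^2bd .$$
By (2.4), $d\vartheta\ge-C\,ds$. So if $|\vartheta|=a$ at some point, then $|\vartheta|\ge a/2$ on an adjacent interval of length $ca$. Hence $|\vartheta|\le Cd^{1/3}$. For small $d$ there are no tips, and $\Gamma$ is a $C^1$ graph.

**Step 2.** We claim that if in addition $\{h=0\}$ is a null set and $d$ is small, then
$$\|h'\|_2^2\le C\mathcal D.\tag{4.1}$$
For such a state $\gamma(\sin\vartheta)_x=W-\mu$ almost everywhere. Thus $\mu$ has mean $\sigma^2$, and $|\mu-\sigma^2|\le C\mathcal D^{1/2}$. Testing the equation with $h-d$ and using Lemmas 5.2 and 5.5, we get
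$$c\|h'\|_2^2\le5U+C\mathcal D^{1/2}\|h'\|_2\le C\bigl(\|h-d\|_2+\mathcal D^{1/2}\bigr)\|h'\|_2.\tag{4.2}$$

If (4.1) fails, there are such states with $d_n\to0$, $a_n:=\|h_n'\|_2>0$ and $\mathcal D_n=o(a_n^2)$. A subsequence of $(h_n-d_n)/a_n$ converges weakly in $H^1$ to a function $v$ with zero mean, and $v\ne0$ by (4.2). Dividing the equation by $a_n$ and applying Lemma 5.5 gives
$$\gamma v''=-4\sigma^2|\partial_x|v .$$
So $4\sigma^2/\gamma$ is one of the frequencies $2\pi k/b$, that is, $b=kb_c$. This contradicts the hypothesis.

**Step 3.** Let $\mathcal B$ be the set of times at which $\{h(t)=0\}$ is null. For a.e. $t\in\mathcal B$ and $p_t$-almost every state we have $\gamma b-E\le U\le C\mathcal D$. Indeed, this follows from (4.1) and Lemma 5.5 if $\mathcal D\le1$, and from $U\le\sigma^2bd$ otherwise. Set
$$f(t):=\gamma b-E_0+\frac12\int_0^t\langle\mathcal D\rangle .$$
By Definition 3.1(iii), $f\le\gamma b-E\le\sigma^2bd$. Hence $f'\ge cf$ a.e. on $\mathcal B$, and $|\mathcal B|\le C\log(\sigma^2bd/f(0))$.

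The times with $\langle\mathcal D\rangle_t>1$ have measure at most $2\sigma^2bd$. At almost every other time, Step 1 applies to a state with height function $h(t)$.

Finally, let $k=2\pi/b$. By Lemmas 5.2 and 5.5,
$$\frac{d}{da}E(d+a\cos kx)=\frac{ab}2(\gamma k^2-4\sigma^2k)+o(a).$$
The bracket is negative when $b>b_c$, which proves the last assertion. ∎

### 4.2. The case of a thick film

We now assume $E_0<0$. The energy $E$ is invariant under vertical translations. Moreover, $U$ is proportional to $\sigma^2$ and vanishes only for flat profiles. So any given nonflat shape has negative energy, at every thickness, once the mismatch is large enough.

We say that a profile is *fissured*, with constant $C$, if one period consists of $N\ge1$ *columns* alternating with $N$ *fissures*, as follows.

* A column is an arc that rises vertically from a height $y_0\le C$ into the strip $|y-d|\le C$, stays in that strip, and then descends vertically to the height $y_0$.
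* A fissure is the arc between two consecutive columns. It lies in $\{y\le C\}$, and its horizontal width is at most $e^{-d/C}$.
* At least one fissure touches the substrate.

If a fissure has width zero, the two adjacent walls coincide and form a crack that ends at a tip.

**Proposition 4.2.** *There are $d_0,c_0,C>0$ with the following property. Let $(\Gamma,\mu)$ be a state with*
$$d\ge d_0,\qquad E\le E_0<0,\qquad\delta:=\operatorname{osc}\mu\le c_0\min\{1,|E_0|\}/d .$$
*Then $\Gamma$ is fissured with constant $C$, and*
$$2N\gamma(d-C)\le E_0+\sigma^2bd,\qquad\sup_\Omega|D^2\chi|\ge e^{d/C}.\tag{4.3}$$
*If $\Gamma$ is even, every fissure centered on an axis of symmetry has width zero.*

*Proof.* We have $\gamma L\le U\le\sigma^2bd$. Choose $c_0$ so small that
$$\delta L\le\gamma/20,\qquad\delta bd<|E_0|,\qquad\delta\le\min\{1,\gamma/b\}.$$
The number $d_0$ will be increased finitely many times.

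**Step 1: the profile touches the substrate.** Otherwise $\gamma\,d(\sin\vartheta)=\omega-\mu\,dx$ everywhere. Integrating gives $|\mu-\sigma^2|\le\delta$. Testing with $y$ and using Lemma 5.2, we obtain
$$-\gamma L\le-\gamma\int\sin^2\vartheta\,ds=R(ye_2)-\int\mu y\,dx\le-U+\delta bd .$$
Thus $|E_0|\le\delta bd$, a contradiction. Hence $\min y=0$, and Lemma 5.1(iv) gives
$$\|\chi\|^2_{H^2(\{y>\ell\})}\le Ce^{-c\ell}\qquad\text{for }\ell\ge-1.\tag{4.4}$$

**Step 2: the size of $\mu$.** Let $r:=\gamma/\max\mu^+\in(0,\infty]$. At a highest point $\vartheta=0$, because $\vartheta$ jumps only upward. If $r>b/2$, Lemma 5.4 places under that point a semicircle, of radius at most $b$, that spans a whole period. This is impossible, since $\max y\ge d>b$ and $\min y=0$. Together with (2.4), this gives
$$c\le r\le b/2,\qquad\mu>0 .$$
The function $\sin\vartheta+x/r$ is nondecreasing. Cutting an arc at the first parameter where $\sin\vartheta$ becomes positive, we obtain:

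> $(*)$ An arc of horizontal width at most $r/2$ consists of an initial part with $\sin\vartheta\le1/2$ and a final part with $\sin\vartheta\ge-1/2$.

On these two parts $x-y$ and $x+y$, respectively, increase at rate at least $1/3$. So one period of $\Gamma$ has length at most $C$ in every horizontal strip of height one.

**Step 3: decay of $W$.** By (2.4) with a cutoff $\eta(y)$, and by (4.4), we have $\omega(\{y>\ell\})\le Ce^{-c\ell}$. So there are no tips above a fixed height.

By (2.3), above a fixed height the angle $\vartheta$ oscillates by at most $\pi/3$ on every arc of a fixed small length. By Lemma 5.4, each such arc carries a chart of fixed size, whose direction $e$ is the normal at the midpoint. Lemma 5.3 with $X=\zeta e$, where $\zeta$ is a cutoff, and (4.4) give
$$\int_{s-c}^{s+c}W\le Ce^{-cy(s)}$$
whenever $y(s)$ is large. We integrate in $s$ and use the length bound of Step 2. This yields $y_0\le C$ such that $\{y\ge y_0\}$ contains no tip and
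$$\int_{\{y>y_0\}}W\,ds\le\gamma/20 .$$

**Step 4: the columns.** Let $(s_1,s_2)$ be a component of $\{y>y_0\}$, and let $y_*=y(s_*)$ be its greatest height. Then $\Theta(s_*)=0$, and $\gamma(\Theta_s+1/r)=W+\max\mu-\mu$ on this component. Hence
$$\Bigl|\Theta(s)-\frac{s_*-s}r\Bigr|\le\frac1{10}\qquad\text{on }[s_1,s_2].\tag{4.5}$$
Call the component a column if $y_*>y_0+b$. By (4.5), a column consists of an ascending vertical wall, a cap of horizontal width at least $r$ lying above $y_*-b$, and a descending vertical wall. There is at least one column, since $\max y\ge d$. The remaining arcs, which we call fissures, lie in $\{y\le y_0+b\}$.

We now use the horizontal balance (2.5). By (4.4), $|R(\xi e_1)|\le C\|\xi\|_{C^2}$. Also
$$\int\mu\xi\,dy=-\frac\gamma r\int\xi'h\,dx+O(\delta L\|\xi\|_\infty).$$
Taking for $\xi'$ a given function $\zeta$ minus its mean, we obtain
$$\Bigl|\int\zeta\,(h-d)\,dx\Bigr|\le C\|\zeta\|_{C^1}.$$
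A bump $\zeta$ supported under a cap gives $|y_*-d|\le C$. Hence $L\ge2N(d-C)$, which implies the first inequality in (4.3). A bump supported over a fissure of width $2w>0$ gives $(d-C)w\le C/w$. So
$$w\le Cd^{-1/2}.$$

**Step 5: the force needed to hold a wall.** Fix a fissure of width $2w>0$. By $(*)$, after a reflection if necessary, we may assume that
$$\sin\vartheta\ge-1/2\quad\text{on the part of }\Gamma\text{ over }(x_1-w,x_1],\tag{4.6}$$
where $x_1$ is the abscissa of the ascending wall that follows the fissure.

If $\Gamma$ is even and the fissure is centered on an axis, then (4.6) holds directly. Indeed, the right limit of $\vartheta$ at the center is nonnegative, and $w\le r/2$.

The part of $\Gamma$ in (4.6) contains no tip. Let $s_0$ be the first parameter with $x(s_0)=x_1$. We call $z(s_0)$ the *foot* of the wall. Then $\Theta(s_0)\le\pi/2$ by continuity, while (4.5) gives $\Theta(s_1)\ge cd$ at the start $s_1$ of the column.

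Move the origin to the foot. Since $s_1-s_0\le y_0$ and $\mu>0$, Definition 2.1(b) gives
$$\int_0^{y_0}W(0,y)\,dy\ge cd.\tag{4.7}$$
In the last two steps we bound this integral from above.

**Step 6: a logarithmic bound.** Let $a:=\min\{r,1\}$. The strip $(0,a)\times(-\infty,y_0+2)$ lies in $\Omega$, and $\chi=|\nabla\chi|=0$ on the half-line $\{x=0,\ y>0\}$. The boundary estimate for biharmonic functions clamped on a segment gives, for $0<y\le y_0$ and $\rho\le\min\{y,a\}$,
$$\sup_{(0,\rho/2)\times(y-\rho/2,\,y+\rho/2)}|D^2\chi|^2\le\frac C{\rho^2}\int_{(0,\rho)\times(y-\rho,\,y+\rho)}|D^2\chi|^2.\tag{4.8}$$

Set $A(\rho):=\int_{(0,\rho)\times(-\rho,\rho)}|D^2\chi|^2$, so that $A(a)\le C$ by (4.4). Let $M\ge4$ and $2M\rho\le a$. Translate the rectangle upward by $M\rho$, and apply Lemma 5.1(iii) and (4.8). This gives
$$A(\rho)\le2\sigma^2bM\rho+CM^{-2}A(2M\rho).$$
Fixing $M$ large and iterating, we find $A(\rho)\le C\rho$ for $\rho\le a$. By (4.8) and (4.4),
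$$W(0,y)\le C/y\qquad\text{for }0<y\le y_0.\tag{4.9}$$

By (4.6), $h\le w$ on $(-w,0)$. So the translate $\chi(\cdot+(\ell+w)e_2)$ vanishes on $(-w,0)\times(-\ell,\infty)$, and Lemma 5.1(iii) yields
$$\int_{(-w,0)\times(-\ell,\infty)}|D^2\chi|^2\le\sigma^2b(\ell+w)\qquad\text{for }\ell>0.\tag{4.10}$$
In particular $\int_{(-w,w)^2}|D^2\chi|^2\le Cw$.

Let $\zeta$ be a cutoff adapted to $(-w,w)^2$ and equal to $1$ on $[-w/2,w/2]^2$. By Definition 2.1(c) and Lemma 5.1(i),
$$\int W\zeta\sin\vartheta\,ds=R(-\zeta e_1)\le\frac Cw\int_{(-w,w)^2}|D^2\chi|^2\le C .$$
By (4.6), $\zeta\sin\vartheta\ge-\cos\vartheta$, and $\int W\,dx\le\sigma^2b$. Therefore
$$\int_0^{w/2}W(0,y)\,dy\le C.\tag{4.11}$$
Now (4.7), (4.9) and (4.11) give $cd\le C+C\log(1/w)$. Hence $2w\le e^{-d/C}$, and $\Gamma$ is fissured.

Across a fissure $\sin\vartheta$ increases from $-1$ to $1$. By (2.3), the fissure has $\omega$-measure at least $2\gamma$. So either it contains a tip, or $\operatorname{ess\,sup}W\ge\gamma/w$. In both cases the second inequality in (4.3) follows.

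**Step 7: symmetry removes the logarithm.** Suppose that $\Gamma$ is symmetric about the center line $x=-w$ of the fissure, and that $w>0$. By uniqueness $\chi$ is symmetric too, so $\chi_x=0$ on that line. The trace
$$g(y):=\chi_x(0,y)=\int_{-w}^0\chi_{xx}\,dx$$
vanishes for $y>0$. By (4.10),
$$\int_{-\ell}^0g^2\,dy\le Cw\ell\qquad\text{for }\ell\ge w/2.\tag{4.12}$$

Following the idea of Westergaard's representation [22], set
$$\Phi:=\chi_x-\tfrac x2\Delta\chi\qquad\text{in }(0,a)\times(-a,a).$$
This function is harmonic, and $\|\Phi\|_2\le C$. Since $\Delta\chi$ is harmonic and square integrable, interior estimates show that $x\Delta\chi$ is locally in $H^1$ up to $x=0$, with zero trace. So $\Phi$ has trace $g$. On the wall $\chi_{yy}=0$, whence $\Phi_x=\Delta\chi/2$ and $W=4\Phi_x^2$.

Subtract from $\Phi$ the half-plane Poisson integral of $g1_{(-a/2,0)}$. The difference is bounded in $L^2$, and it extends by odd reflection across $\{0\}\times(-a/2,a/2)$. Therefore, for $w/2\le y\le a/4$,
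$$|\Phi_x(0,y)|\le C+\frac1\pi\int_0^{a/2}\frac{|g(-\ell)|}{(y+\ell)^2}\,d\ell\le C+C\sum_{j\ge0}\frac{2^jy\sqrt w}{(2^jy)^2}\le C+\frac{C\sqrt w}y,$$
where we used (4.12) on dyadic intervals. It follows that $\int_{w/2}^{a/4}W(0,y)\,dy\le C$.

Together with (4.9) and (4.11), this bounds the left-hand side of (4.7) independently of $w$ and $d$. For large $d$ this is a contradiction. Hence $w=0$. ∎

**Theorem 4.3.** *Let $d\ge d_0$ and $E_0<0$. For every weak solution, the conclusions of Proposition 4.2 hold for all times and states outside a set of $dt\otimes p_t$-measure at most*
$$T_*:=\frac{Cd^4}{\min\{1,E_0^2\}}.$$

*Proof.* Almost every state has $E\le E_0$ and $L\le Cd$. Since $\operatorname{osc}\mu\le(L\mathcal D)^{1/2}$, Proposition 4.2 applies whenever $\mathcal D\le c\min\{1,E_0^2\}/d^3$. By Definition 3.1(iii), $\int_0^\infty\langle\mathcal D\rangle\,dt\le2\sigma^2bd$. The claim follows from Chebyshev's inequality. ∎

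We come to the main result of this section.

**Theorem 4.4.** *Let $\sigma^2b>2\gamma$. There are $d_2,C_1>0$ with the following property. Let $\Gamma_0$ be even, with $d\ge d_2$ and $E_0<0$. If $\sigma^2b\ge4\gamma$, assume also that $E_0\le(4\gamma-\sigma^2b)d-C_1$. Then every even weak solution cracks in finite time:*

*(i) Outside a set of $dt\otimes p_t$-measure at most $T_*$, the profile has exactly one crack per period. This crack runs from the substrate to a height at least $d-C$.*

*(ii) For all $t$ outside a set of measure at most $T_*$, the function $h(t)$ has a cusp, and the stress of $p_t$-almost every state is unbounded.*

*For every $d\ge d_2$ there are smooth positive graphs satisfying the hypotheses.*

*Proof.* For $d_2$ and $C_1$ large, the first inequality in (4.3) forces $N=1$. The only fissure of an even profile is centered at $x=0$ or at $x=b/2$. So it has width zero, and (i) follows from Theorem 4.3.

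Outside a set of times of measure at most $T_*$, the measure $p_t$ gives positive mass to states as in (i). At such times $h(t)$ has a cusp, and (ii) follows from parts (iv) and (iii) of Proposition 2.2.

To find initial data, take the flat film with one vertical cut of depth $\ell<d$. By Lemma 5.1(iv), its energy is at most $(2\gamma-\sigma^2b)\ell+C$. If $\sigma^2b<4\gamma$, any large $\ell$ satisfies the hypotheses, independently of $d$. Otherwise $\ell=d-1$ satisfies them strictly when $d$ is large. The approximation used in Theorem 3.4, followed by mollification, gives smooth positive even graphs with almost the same energy. ∎

**Remark 4.5.** The condition $\sigma^2b>2\gamma$ is necessary for profiles with negative energy to exist. Indeed, $L\ge2(d-\min y)$ and $U\le\sigma^2b(d-\min y)$. We do not know whether fissures close exactly without symmetry. Heuristically, a shear component of the crack-tip field makes (4.9) sharp.

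## 5. Appendix

### 5.1. Estimates for the Airy function

Let $M$ exceed the height of the profiles under consideration. Then $\chi$ minimizes on $\mathcal X(F)$ the functional
$$I(\chi):=\int_{\mathbb T\times\mathbb R}|D^2\chi-S1_{\{y<M\}}|^2,\qquad\text{and}\qquad\mathcal E=\sigma^2bM-\min I.\tag{5.1}$$
Part (ii) below is a version of Chambolle's stability theorem [5]. Part (iii) uses the translation method of Savaré [18].

**Lemma 5.1.** *Let $\Gamma$ be a profile, and let $m:=\min y$.*

*(i) On a square $Q_\rho$ centered at a point of $F$, every $\psi\in\mathcal X(F)$ satisfies*
$$\rho^{-2}\|\psi\|_2+\rho^{-1}\|\nabla\psi\|_2\le C\|D^2\psi\|_2 .$$
*The functions that vanish near $F$ are dense in $\mathcal X(F)$.*

*(ii) If profiles $\Gamma_n$ of bounded length converge uniformly to $\Gamma$, then $\chi_n\to\chi$ in $H^2_{\rm loc}$ and $U(\Gamma_n)\to U(\Gamma)$.*

*(iii) For $\ell>0$, $\|D^2\chi(\cdot+\ell e_2)-D^2\chi\|_2^2=\sigma^2b\ell$.*

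*(iv) We have $0\le\sigma^2b(d-m)-U\le C$. Moreover, $\|\chi\|^2_{H^2(\{y>m+\ell\})}\le Ce^{-c\ell}$ for $\ell\ge-1$.*

*Proof.* (i) Both $\psi$ and $\nabla\psi$ vanish on a vertical segment of length $\rho$ in $Q_\rho$, so Poincaré's inequality applies. Let $\eta_\varepsilon$ be a cutoff at scale $\varepsilon$ that equals $1$ near $F$. Cover its support by squares of size $C\varepsilon$ centered in $F$, with bounded overlap. Then
$$\|D^2(\eta_\varepsilon\psi)\|_2^2\le C\int_{\{\operatorname{dist}(\cdot,F)<C\varepsilon\}}|D^2\psi|^2\to0,$$
because $D^2\psi=0$ a.e. on $F$.

(ii) Each vertical half-line in $F$ is a limit of vertical half-lines in $F_n$. By compactness of traces, weak limits of the $\chi_n$ belong to $\mathcal X(F)$. Conversely, an element of $\mathcal X(F)$ that vanishes near $F$ lies in $\mathcal X(F_n)$ for large $n$. By (i), the minima of $I$ converge. Hence the minimizers converge strongly. The areas $\int y\,dx$ also converge, and so do the values of $U$.

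(iii) The translate belongs to $\mathcal X(F)$, and its energy in (2.1) is $U+\sigma^2b\ell$. Since $\chi$ is an orthogonal projection, Pythagoras' theorem gives the identity.

(iv) The function $\chi_0:=\frac\sigma2(m-y)_+^2$ belongs to $\mathcal X(F)$ and has energy $\sigma^2b(d-m)$. Let $\psi:=\chi-\chi_0$. By orthogonality,
$$\sigma^2b(d-m)-U=\|D^2\psi\|_2^2=\sigma\int_{\{y>m\}}\psi_{yy}=-\sigma\int\psi_y(x,m)\,dx\le C\|D^2\psi\|_2 .$$
The last step uses Poincaré's inequality in a horizontal strip above $m$, which is crossed by a half-line of $F$. This proves the first claim.

For $\ell\ge m$, test the equation with $\eta(y)\chi$, where $\eta$ passes from $0$ to $1$ on $[\ell,\ell+1]$. We obtain
$$\int_{\{y>\ell+1\}}|D^2\chi|^2\le C\int_{\{\ell<y<\ell+1\}}|D^2\chi|^2 .$$
Iteration and Poincaré's inequality give the exponential decay. ∎

### 5.2. Variations of the elastic energy

The definitions of $U$ and $\mathcal E$ do not require $y\ge0$, and we drop this restriction here.

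**Lemma 5.2.** *The energy $\mathcal E$ is nondecreasing in $\Omega$. If $X=\eta e_2$, then $R(X)$ is the derivative of $\mathcal E$ along $\mathrm{id}+tX$ at $t=0$. In particular,*
$$R(e_2)=\sigma^2b,\qquad U\le\sigma^2bd-R(ye_2)\le5U .$$

*Proof.* Monotonicity follows from (5.1). The map $\psi\mapsto\psi_t:=\psi\circ(\mathrm{id}+tX)^{-1}$ is a bijection between the admissible classes. Since $\psi_t-\psi$ has compact support, the linear part of $I$ is unchanged. A change of variables gives
$$I(\psi_t)=I(\psi)-t\int T(\psi,X)+O(t^2)\|\psi\|^2_{H^2(\operatorname{supp}X)} .$$
The minimizers of these quadratic functionals converge to $\chi$ as $t\to0$. So the minimum has derivative $-R(X)$.

Vertical translations do not change $U$, which gives $R(e_2)=\sigma^2b$. For the stretching $y\mapsto\lambda y$, use the bijection $\psi\mapsto\lambda^2\psi(x,y/\lambda)$. The value of $U$ for the stretched profile is
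$$\min_{\psi\in\mathcal X(F)}\int_\Omega\lambda(\psi_{yy}-\sigma)^2+2\lambda^3\psi_{xy}^2+\lambda^5\psi_{xx}^2 .$$
For $\lambda\ge1$ this lies between $\lambda U$ and $\lambda^5U$. Differentiating at $\lambda=1$ concludes the proof. ∎

A *chart* over an open interval $I$ is a set
$$O=\{z(s)-\ell e:\ s\in I,\ 0<\ell<\rho\}\subset\Omega,$$
where $e$ is a unit vector with $\nu\cdot e\ge\lambda>0$ on $I$. It is a Lipschitz domain. Lipschitz graphs are covered by charts with $e=e_2$.

We use two published results on bounded Lipschitz domains $O$ with connected boundary.

* Let $u\in H^2(O)$ be biharmonic, with $\nabla u|_{\partial O}\in H^1(\partial O)$. Then the nontangential maximal function of $D^2u$ is in $L^2(\partial O)$. Moreover, $D^2u$ has nontangential limits a.e., whose tangential part is the derivative of $\nabla u|_{\partial O}$. This is Verchota's solution of the $L^2$ regularity problem [21], combined with uniqueness in $H^2$.
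* If a harmonic function has its nontangential maximal function in $L^2(\partial O)$, then so does its conjugate. This follows from Dahlberg's area integral theorem [8].

**Lemma 5.3.** *In a chart, $D^2\chi$ has a nontangential limit of the form $P\,\nu\otimes\nu$ at a.e. point of $z(I)$, and $W=P^2\in L^1_{\rm loc}(I)$. If $X$ vanishes near $\partial O\setminus z(I)$, then*
$$\int_OT(\chi,X)=\int_IWX\cdot\nu\,ds .$$

*Proof.* By the density statement in Lemma 5.1(i), $\chi$ and $\nabla\chi$ have zero trace on $z(I)$. By Fubini's theorem we can shrink $O$ slightly so that $\nabla\chi|_{\partial O}\in H^1(\partial O)$. Verchota's theorem gives the limit. It is symmetric and annihilates the tangent, so it has the stated form.

Let $\phi:=X\cdot\nabla\chi$. Integrate (2.2) over the part of $O$ below the translated arc $z(I)-\varepsilon e$. The result is
$$\int_I\bigl(2D^2\chi\,\nu\cdot\nabla\phi-|D^2\chi|^2X\cdot\nu-2\phi\,\partial_\nu\Delta\chi\bigr)\,ds,$$
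evaluated on that arc. As $\varepsilon\to0$, we have $\nabla\phi\to P(X\cdot\nu)\nu$ in $L^2$. So the first two terms tend to $\int P^2X\cdot\nu\,ds$.

The third term equals $\pm2\int\widetilde P\,\phi_s\,ds$, where $\widetilde P$ is the harmonic conjugate of $\Delta\chi$. It tends to zero, because $\widetilde P$ is bounded in $L^2$ and $\phi_s\to0$ in $L^2$. ∎

The next lemma is an interior ball condition of the kind known for minimizers [6, 10].

**Lemma 5.4.** *Suppose that $d\vartheta\ge-K\,ds$ with $K>0$. Then $\sin\vartheta+Kx$ is nondecreasing, and there are at most $Kb/2$ tips per period.*

*For each $s_0$, and each one-sided limit $\nu_0$ of $\nu$ at $s_0$, the open region under the upper semicircle of center $z(s_0)-\nu_0/K$ and radius $1/K$ lies in $\Omega$.*

*If $\nu\cdot e\ge\lambda>0$ on $I$, there is a chart over $I$ of direction $e$ and depth $\lambda/K$. In particular, every parameter other than a tip lies in a chart.*

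*Proof.* The chain rule gives $d(\sin\vartheta)\ge-K\,dx$. Each tip contributes a jump of size $2$, which bounds their number.

Let $y_c(x)$ be the semicircle and let $\vartheta_c$ be its angle. Then $\sin\vartheta_c+Kx$ is constant, and it equals the chosen limit of $\sin\vartheta+Kx$ at $s_0$. Hence, over the projection of the semicircle, $\vartheta\ge\vartheta_c$ for $s>s_0$ and $\vartheta\le\vartheta_c$ for $s<s_0$. So $y-y_c(x)$ has its minimum, zero, at $s_0$.

Finally, $z(s)-\ell e$ lies in the open disc of center $z(s)-\nu/K$ and radius $1/K$ whenever $0<\ell<2\,\nu\cdot e/K$. ∎

**Lemma 5.5.** *If $\|h'\|_\infty$ is small, then $U\le C\|h-d\|_2\|h'\|_2$.*

*Let $h_n=d_n+a_nv_n$, where $a_n\to0$, $\|h_n'\|_\infty\to0$, and the $v_n$ have zero mean and converge to $v$ weakly in $H^1$. Then*
$$(W_n-\sigma^2)/a_n\to-4\sigma^2|\partial_x|v\qquad\text{in distributions.}$$

*Proof.* For $\ell<0$, let $\tilde h(\cdot,\ell)$ be the mollification of $h$ at scale $|\ell|$. The map $(x,\ell)\mapsto(x,\ell+\tilde h)$ is bi-Lipschitz from $\{\ell<0\}$ onto $\Omega$. Let $\ell(x,y)$ be the second component of its inverse.

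The function $\psi:=\sigma\ell^2/2$, extended by zero, belongs to $\mathcal X(F)$, and
$$|D^2\psi-S|\le C\bigl(|\nabla\tilde h|+|\ell||D^2\tilde h|\bigr).$$
By Plancherel's theorem $U\le C\|h\|^2_{\dot H^{1/2}}$, which gives the first claim.

For the second claim, translate so that $d_n=0$, and write $\chi_n=\sigma y^2/2+a_nu_n$ in $\Omega_n$. Then $D^2u_n$ is bounded in $L^2(\Omega_n)$. On $\Gamma_n$ we have $u_n=-\sigma a_nv_n^2/2$ and $\nabla u_n=-\sigma v_ne_2$. So $u_n$ converges weakly to the biharmonic function
$$u=-\sigma y\,e^{y|\partial_x|}v\qquad\text{in }\{y<0\}.$$

Let $\zeta=\varphi(x)\eta(y)$, where $\eta$ has compact support and equals $1$ near $0$. Expand $\int W_n\varphi\,dx=\int_{\Omega_n}T(\chi_n,\zeta e_2)$ in powers of $a_n$. The term of order zero is exactly $\sigma^2\int\varphi\,dx$, and the quadratic term is $O(a_n^2)$. By (2.2), the coefficient of $a_n$ converges to
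$$\int_{\{y<0\}}\Bigl(2\sigma(\zeta u_y)_{yy}+2\sigma D^2u:D^2(y\zeta)-2\sigma(\zeta u_{yy})_y\Bigr)=2\sigma\int\varphi\,u_{yy}(x,0)\,dx .$$
This computation is made for smooth $v$ and extends by density. Since $u_{yy}(\cdot,0)=-2\sigma|\partial_x|v$, the proof is complete. ∎
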